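\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\hP}{\widehat P}
\newcommand{\hE}{\widehat E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{The limit shape of the sparse frog model on $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit shape of the frog model on $\ZZ^d$, $d\ge2$, when the
density $r$ of sleeping particles tends to zero. The shape is asymptotically a
Euclidean ball. Its radius is $\sqrt{2\gamma_dr/d}$ to first order for
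$d\ge3$, where $\gamma_d$ is the escape probability of the simple random walk,
and $\sqrt{\pi r/\log(1/r)}$ for $d=2$. We also identify the first correction.
In every direction the speed is reduced by the fraction
$(\pi^2/2+o(1))/\log^2N$, where $N$ is the number of particles in a diffusive
cell. This proves the Brunet--Derrida prediction for a lattice model of the
reaction $A+B\to2A$ in all dimensions $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

The frog model is one of the simplest lattice versions of the reaction
$A+B\to2A$. It has been studied as a model for the spread of an infection or of
a flame since \cite{TW99,AMP02,RS04}. Its basic result is the shape theorem
\cite{AMP02,AMPR01,RS04}, which says that the visited region grows linearly in
time and approaches a deterministic convex set. The proof is by subadditivity
and says little about this set. It is natural to ask what the set looks like,
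and how large it is, when the particles are sparse. As far as we know, only the
order of magnitude of its size has been determined \cite{CKN}. In this paper we
answer both questions, up to and including the second-order term.

We describe the model informally, leaving the construction to
Section~\ref{sec:setting}. Every site of $\ZZ^d$ carries a sleeping particle,
called a frog, independently with probability $r$. We condition on the presence
of a frog at the origin and wake it up at time $0$. Awake frogs perform
independent discrete-time simple random walks, and a sleeping frog wakes up as
soon as its site is visited. The set of sites visited by time $t$, divided by
$t$, converges to a compact convex set $\cA_r$. This set is the unit ball of a
norm $\mu_r$, the \emph{time constant}.

Three quantities govern the sparse regime. Let $\gamma_d$ be the probability
that the simple random walk never returns to its starting point, and set
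\begin{equation}\label{e:scales}
 n=n_r=\begin{cases}\dfrac{\log(1/r)}{\pi r},&d=2,\\[3mm]
 \dfrac1{\gamma_dr},&d\ge3,\end{cases}
 \qquad v_r=\sqrt{\frac2{dn}},\qquad N=N_r=rn^{d/2}.
\end{equation}
A frog visits about $1/r$ sites in $n$ steps, so $n$ is the time it needs to
find a sleeping frog. If the frogs never competed for sites, they would
resemble a branching Brownian motion with branching rate $1/n$ and covariance
matrix $I/d$, whose speed is $v_r$. Finally, $N$ is the mean number of frogs in
a cube of side $\sqrt n$. It diverges as $r\to0$ in every dimension $d\ge2$.

Our first theorem gives the leading order. We write $\BB(\rho)$ for the closed
Euclidean ball with centre $0$ and radius $\rho$.

\begin{theorem}\label{thm:first}
Let $d\ge2$. As $r\to0$, the sets $v_r^{-1}\cA_r$ converge to $\BB(1)$ in the
Hausdorff distance. Equivalently, $v_r\mu_r(x)\to|x|$ uniformly on compact
sets.
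\end{theorem}

Brunet and Derrida \cite{BD97} predicted that a front of Fisher--KPP type which
is made of $N$ particles per unit cell is slowed down by a universal amount of
order $1/\log^2N$. Our second theorem, which contains the first, establishes
this prediction with its constant.

\begin{theorem}\label{thm:second}
Let $d\ge2$ and $0<\beta_-<\pi^2<\beta_+$. For all sufficiently small $r$,
\begin{equation*}
 \BB\Big(v_r\Big(1-\frac{\beta_+}{2\log^2N_r}\Big)\Big)\subset\cA_r\subset
 \BB\Big(v_r\Big(1-\frac{\beta_-}{2\log^2N_r}\Big)\Big).
\end{equation*}
Thus, uniformly over unit vectors $u$, the speed $1/\mu_r(u)$ equals
\begin{align*}
 &\sqrt{\frac{\pi r}{\log(1/r)}}\,
 \Big(1-\frac{\pi^2+o(1)}{2(\log\log(1/r))^2}\Big)&&\text{if }d=2,\\
 &\sqrt{\frac{2\gamma_dr}{d}}\,
 \Big(1-\frac{2\pi^2+o(1)}{(d-2)^2\log^2(1/r)}\Big)&&\text{if }d\ge3.
\end{align*}
\end{theorem}

In particular, the anisotropy of the lattice is invisible even at the order of
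the correction. The restriction $d\ge2$ is natural. On $\ZZ$ a frog needs of
the order of $r^{-2}$ steps to find another one, so the analogue of $N$ stays
bounded and competition matters already at leading order.

We now compare these results with earlier work. The existence of $\cA_r$ is due
to Alves, Machado, Popov and Ravishankar \cite{AMPR01}, and Kubota \cite{Kub20}
proved that it depends continuously on the initial law. The closest result we
know is that of Can, Kubota and Nakajima \cite{CKN}. They show that $\mu_r$ is
of order $\sqrt{\log(1/r)/r}$ for $d=2$ and of order $r^{-1/2}$ for $d\ge3$.
Theorem~\ref{thm:first} turns these two-sided bounds into an asymptotic
equivalence and identifies the limit. Our proofs do not use \cite{CKN}.

The Brunet--Derrida correction was proved by Mueller, Mytnik and Quastel
\cite{MMQ11} for the one-dimensional Fisher--KPP equation with small noise, and
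by B\'erard and Gou\'er\'e \cite{BG10} for branching random walks on the line
in which the $N$ best particles are selected. Selection models in higher
dimension are studied in \cite{BZ18}. There the size of the whole population is
fixed. In the frog model the population is limited only locally, and the front
is an interface of unbounded extent. We are not aware of an earlier proof of
the correction for such a system in dimension $d\ge2$.

Our starting point is an idea which \v Cern\'y and Wassmer \cite{CW15} used to
classify the scaling limits of randomly trapped random walks. They give each
time block of a walk its own copy of the environment. The blocks become
independent, and the error is carried by the sites that are visited in more
than one block. These sites are negligible when the escape probability is
slowly varying, which covers $d=2$ and $d\ge3$ at once. We refresh the
environment for each \emph{frog}, and obtain a branching random walk. The main
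point is to know how long this replacement remains accurate.
Lemma~\ref{lem:overlap} shows that it is accurate while at most $N^{1-\delta}$
frogs have been used in a neighbourhood. This is the right threshold, because a
neighbourhood contains only about $N$ frogs altogether. The first fact gives
the lower bound on the speed, and the second gives the upper bound.

Several other tools are borrowed. We study the branching random walk in a strip
through the many-to-one formula and small deviation estimates, as in
\cite{Mog74,GHS11,BBS13}. The idea that a fast lineage must contain many rare
ancestors comes from \cite{Pem09,BG10}. The lower bound uses a dynamic
comparison with oriented percolation in the spirit of \cite{Dur84,GM90}.

The paper is organised as follows. Section~\ref{sec:setting} constructs the
model and introduces the random walk that describes a lineage of frogs. The two
inclusions of Theorem~\ref{thm:second} are proved in Sections~\ref{sec:upper}
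and~\ref{sec:lower}. Section~\ref{sec:overlap} contains the proof of the lemma
that justifies the refreshing. A Laplace transform needed throughout is
computed in Appendix~\ref{app}.

\section{Setting and notations}\label{sec:setting}

Under $\PP$, let $(\eta(x))_{x\in\ZZ^d}$ be i.i.d.\ Bernoulli variables with
parameter $r$, and let $(S^x)_{x\in\ZZ^d}$ be simple random walks with
$S^x_0=x$, independent of each other and of $\eta$. A site $x$ is
\emph{occupied} if $\eta(x)=1$. We put $\PP_0=\PP[\,\cdot\mid\eta(0)=1]$ and
\[
 \tau(x,y)=\inf\{j\ge0:S^x_j=y\}.
\]
A \emph{path} with $g$ links is a sequence of distinct sites $x_0,\dots,x_g$
such that $x_0,\dots,x_{g-1}$ are occupied and all $\tau(x_{i-1},x_i)$ are
finite. Its \emph{duration} is $\sum_i\tau(x_{i-1},x_i)$. It is a \emph{chain}
if $x_g$ is occupied as well. The set $\cV_t$ of sites visited by time $t$
consists of the endpoints of the paths from $0$ with duration at most $t$.

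The shape theorem of \cite{AMPR01} provides a deterministic compact convex set
$\cA_r$ such that, for every $\varepsilon\in(0,1)$, $\PP_0$-a.s.\ for all
large $t$,
\[
 (1-\varepsilon)t\cA_r\subset\cV_t+(-\tfrac12,\tfrac12]^d
 \subset(1+\varepsilon)t\cA_r.
\]
For every unit vector $u$ it follows that
\begin{equation}\label{e:support}
 h_r(u):=\max_{x\in\cA_r}u\cdot x
 =\lim_{t\to\infty}\frac1t\max_{x\in\cV_t}u\cdot x\qquad\PP_0\text{-a.s.}
\end{equation}

Throughout, $L=\log N$, the density $r$ is small, and asymptotic notation
refers to $r\to0$. Constants $c,C\in(0,\infty)$ may change from line to line.
They may depend on $d$ and on the parameters fixed in a given section, but not
on $r$ or on the direction $u$. In limit theorems we allow $u$ to vary with
$r$, so that all statements are uniform in $u$.

The link from $x$ to $y$ is recorded in diffusive units as
\[
 (T,X)=\big(\tau(x,y)/n,\ (y-x)\sqrt{d/n}\big)\in(0,\infty)\times\RR^d.
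\]
For a path, $(T_l,X_l)$ denotes the sum of its first $l$ links. A frog placed
in a fresh environment produces links to occupied sites with intensity measure
\[
 m=r\sum_{y\ne0}\sum_{j\ge1}\PP[\tau(0,y)=j]\,\delta_{(j/n,\;y\sqrt{d/n})}.
\]
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:laplace}
Uniformly on compact subsets of $\{(s,\xi)\in\RR\times\RR^d:s>|\xi|^2/2\}$,
\[
 M(s,\xi):=\int e^{-sT+\xi\cdot X}\,dm=\frac1{s-|\xi|^2/2}+O(N^{-c}).
\]
\end{lemma}

Fix a unit vector $u$ and $\beta>0$. Write $X^\perp=X-(u\cdot X)u$ and
\begin{equation}\label{e:U}
 U=U^\beta(T,X)=(2-\beta L^{-2})T-\sqrt2\,u\cdot X.
\end{equation}
For $T=t/n$ and $X=x\sqrt{d/n}$ this reads
\begin{equation}\label{e:lag}
 U=\sqrt{2d/n}\,\Big(v_r\Big(1-\frac\beta{2L^2}\Big)t-u\cdot x\Big),
\end{equation}
so $U$ measures the lag behind a moving hyperplane. Let
\[
 \psi=\int e^{-U}dm,\qquad d\hP=\psi^{-1}e^{-U}dm.
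\]
We also write $\hP$ for the law of the random walk $(T_l,X_l)_{l\ge0}$ whose
steps have distribution $\hP$, and we put $U_l=U(T_l,X_l)$.

Distinct sites carry independent data. Hence, for every site $x$ and every
function $F\ge0$ of $g$ links,
\begin{equation}\label{e:mto}
 \EE\Big[\sum_{\text{chains from $x$ with $g$ links}}F\Big]
 \le r\int F\,dm^{\otimes g}=r\psi^g\,\hE[e^{U_g}F].
\end{equation}
The same bound holds for paths if the factor $r$ is omitted.

\begin{lemma}\label{lem:walk}
\begin{enumerate}[(i)]
\item $\psi=1+\beta L^{-2}+O(L^{-4})$.
\item $\hE[e^{c(T_1+|X_1|)}]\le C$. Moreover, for all $g\ge1$ and $\rho>0$,
\[
 \hP[T_g\le g/2]\le e^{-cg},\qquad
 \hP\big[\max_{l\le g}|X_l|\ge\rho\big]\le e^{Cg-c\rho}.
\]
\item Under $\hP$, the process $L^{-1}(U_g,T_g-g,X_g^\perp)$, with
$g=\lfloor tL^2\rfloor$, converges in law to $(\sqrt2B^0_t,B^1_t,B^\perp_t)$.
Here $B^0,B^1,B^\perp$ are independent standard Brownian motions of dimensions
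$1$, $1$ and $d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varepsilon=\beta L^{-2}$. By Lemma~\ref{lem:laplace},
$\psi=(1-\varepsilon)^{-1}+O(N^{-c})$, which gives (i). For
$|a|,|\zeta|\le1/10$ the same lemma gives
\begin{equation}\label{e:mgf}
 \hE[e^{-aT_1+\zeta\cdot X_1}]
 =\frac{1-\varepsilon}{1-\varepsilon+a-\sqrt2\,u\cdot\zeta-|\zeta|^2/2}
 +O(N^{-c}).
\end{equation}
Part (ii) follows by the exponential Markov inequality.

The second derivatives of the left-hand side of \eqref{e:mgf} are bounded near
the origin. Taking difference quotients with step $N^{-c/2}$, we obtain
$\hE[T_1]=1+O(L^{-2})$ and $\hE[X_1]=\sqrt2u+O(L^{-2})$. Thus
$(U_1,T_1-1,X_1^\perp)$ has mean $O(L^{-2})$, which is negligible in the
scaling of (iii).

By \eqref{e:mgf}, the limit law of $(T_1,X_1)$ is that of $(T,\sqrt2Tu+B_T)$,
where $T$ is standard exponential and $B$ is an independent $d$-dimensional
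Brownian motion. Moments converge by (ii). So the covariance of
$(U_1,T_1,X_1^\perp)$ tends to that of $(-\sqrt2u\cdot B_T,T,B_T^\perp)$,
which is diagonal with entries $2,1,\dots,1$. Donsker's theorem for triangular
arrays yields (iii).
\end{proof}

The next lemma is the source of the constant $\pi^2$.

\begin{lemma}\label{lem:strip}
Fix $w>0$ and let $W=wL$.
\begin{enumerate}[(i)]
\item If $\beta w^2<\pi^2$, then
\[
 \sum_{g\ge0}\psi^g\,\hP\big[U_l\in[-W,0]\text{ for all }l\le g\big]\le CL^2.
\]
\item If $\beta w^2>\pi^2$, there is $K\ge1$ such that the following holds with
$k=\lceil KL^2\rceil$. For all $y_0\in[W/3,2W/3]$, $|y_1|\le L$, and
$y_2\perp u$ with $|y_2|\le4L$,
\[
 \psi^k\,\hP\left[\begin{array}{c}
 y_0+U_l\in[0,W]\text{ for all }l\le k,\quad y_0+U_k\in[W/3,2W/3],\\
 |y_1+T_k-k|\le L,\quad|y_2+X_k^\perp|\le L\end{array}\right]\ge4.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
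For fixed $K$ and $k=\lceil KL^2\rceil$ we have $\psi^k\to e^{\beta K}$. We use
two consequences of the sine expansion of the heat kernel of an interval, valid
for large $K$. From any starting point, $\sqrt2B^0$ stays in $[0,w]$ up to time
$K$ with probability at most $Ce^{-\pi^2K/w^2}$. From any point of
$[w/3,2w/3]$, it stays in $(0,w)$ and ends in $(w/3,2w/3)$ with probability at
least $ce^{-\pi^2K/w^2}$. The constants do not depend on $K$.

(i) Choose $K$ with $Ce^{(\beta-\pi^2/w^2)K}<1/2$. Apply
Lemma~\ref{lem:walk}(iii) and the portmanteau theorem along convergent
sequences of rescaled starting points. For small $r$ this gives
\[
 \psi^k\sup_{y\in[-W,0]}\hP\big[y+U_l\in[-W,0]\text{ for all }l\le k\big]
 \le\tfrac12.
\]
By the Markov property the $g$-th term of the series is at most
$\psi^k2^{-\lfloor g/k\rfloor}$, and (i) follows.

(ii) Argue in the same way with open sets. The constraints on $B^1_K$ and
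$B^\perp_K$ are independent of $B^0$ and have probability at least $cK^{-d/2}$.
Hence the limit inferior of the expression in (ii) is at least
$cK^{-d/2}e^{(\beta-\pi^2/w^2)K}$, uniformly in the starting point. This
exceeds $4$ when $K$ is large.
\end{proof}

\section{Proof of Theorem~\ref{thm:second}: the upper bound}\label{sec:upper}

The outer inclusion in Theorem~\ref{thm:second} is equivalent to the following
statement.

\begin{proposition}\label{prop:upper}
Let $0<\beta_-<\pi^2$. For small $r$ and all unit vectors $u$,
\[
 h_r(u)\le v_r\big(1-\beta_-/(2L^2)\big).
\]
\end{proposition}

Fix $\beta\in(\beta_-,\pi^2)$ and $\delta>0$ with $\beta(1+\delta)^2<\pi^2$.
In this section $U$, $\psi$ and $\hP$ refer to $\beta$, and
\[
 W=(1+\delta)L,\qquad k=\lceil L^4\rceil,\qquad b=(\beta-\beta_-)/4,\qquad
 U^-=U^{\beta_-}=U+4bL^{-2}T.
\]
For $z\in\ZZ^d$ define the cell
$Q_z=\{x\in\ZZ^d:x\sqrt{d/n}\in z+[0,1)^d\}$. It has at most $Cn^{d/2}$ sites,
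so \eqref{e:mto} gives
\begin{equation}\label{e:cell}
 \EE\Big[\sum_{\text{chains from $Q_z$ with $g$ links}}F\Big]
 \le CN\psi^g\,\hE[e^{U_g}F].
\end{equation}
For $a\in\RR$, let $E(z,z',a)$ be the event that some chain with $k$ links
starts in $Q_z$, ends in $Q_{z'}$, and satisfies $U^-_k\le a$.

\begin{lemma}\label{lem:sum}
Let $\alpha=L^{-3/2}$. Then
\[
 \sigma:=\sup_z\sum_{z'\in\ZZ^d}\sum_{a\in\ZZ}e^{-\alpha a}\,
 \PP[E(z,z',a)]^{1/2}\longrightarrow0.
\]
\end{lemma}

We first deduce the proposition. We need Reimer's inequality \cite{Rei00}: on a
finite product of finite probability spaces, the probability that events
$E_1,\dots,E_q$ occur on pairwise disjoint sets of coordinates is at most
$\prod_i\PP[E_i]$.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Take $r$ so small that $e^\alpha\sigma\le1/2$. Consider a chain
$0=x_0,\dots,x_{qk}$ with $U^-_{qk}\le0$, and cut it into $q$ blocks of $k$
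links. Let $z_i$ be the index of the cell of $x_{ik}$, and let $a_i$ be the
increment of $U^-$ along the $i$-th block, rounded up to an integer. Then
$\sum_ia_i\le q$, and every event $E_i=E(z_{i-1},z_i,a_i)$ occurs.

The event $E_i$ is witnessed by the coordinates $(\eta(x),S^x)$ at the sites of
the $i$-th block. Only consecutive blocks share a site. Hence the $E_i$ with
$i$ odd occur disjointly, and so do those with $i$ even. For prescribed
$(z_i,a_i)_{i\le q}$, the probability that such a chain exists is therefore at
most
\[
 \min\Big(\prod_{i\text{ odd}}\PP[E_i],\prod_{i\text{ even}}\PP[E_i]\Big)
 \le\prod_{i=1}^q\PP[E_i]^{1/2}.
\]
To apply Reimer's inequality here, first restrict to chains from $0$ of
duration at most $t$. They involve finitely many sites and finitely many steps
of each walk. Then let $t\to\infty$.

We sum over $(z_i,a_i)$, using
$\mathbf 1_{\{\sum a_i\le q\}}\le e^{\alpha q}\prod_ie^{-\alpha a_i}$, and get
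\[
 \PP[\text{some chain from $0$ with $qk$ links has }U^-_{qk}\le0]
 \le(e^\alpha\sigma)^q\le2^{-q}.
\]
Almost surely this event occurs for finitely many $q$ only. For each fixed $q$,
the sum of $e^{-U^-_{qk}}$ over the chains from $0$ has finite mean, by
\eqref{e:mto} and $U^-\ge U$. So there is an a.s.\ finite $\Gamma$ such that
$U^-_{qk}\ge-\Gamma$ for all $q$ and all chains from $0$ with $qk$ links.

Now keep $r$ fixed. The sum of $e^{-U^-_g}$ over the paths from a given site
with $g\le k$ links has mean at most a constant $C(r)$. The probability that
such a path starts within distance $t$ of the origin and has
$U^-_g\le-\sqrt t$ is thus at most $C(r)t^de^{-\sqrt t}$. Almost surely this
does not happen for any large integer $t$.

Every path from $0$ of duration at most $t$ consists of a chain whose number of
links is a multiple of $k$, followed by a path with at most $k$ links that
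starts within distance $t$ of the origin. For large $t$ it therefore satisfies
$U^-\ge-\Gamma-\sqrt t$. By \eqref{e:lag},
\[
 \max_{x\in\cV_t}u\cdot x\le v_r\big(1-\beta_-/(2L^2)\big)t
 +\sqrt{n/(2d)}\,(\Gamma+\sqrt t).
\]
The proposition follows from \eqref{e:support}.
\end{proof}

It remains to prove Lemma~\ref{lem:sum}. The key step uses the fact that a cell
contains only about $N$ frogs. Most likely none of them starts a lineage that
crosses a strip of width $(1+\delta)\log N$.

\begin{lemma}\label{lem:rare}
For all $z,z'$ we have $\PP[E(z,z',bL^2)]\le N^{-c}$.
\end{lemma}

\begin{proof}
Consider a chain from $Q_z$ with $k$ links and $U^-_k\le bL^2$. Call it
\emph{atypical} if $T_k\le k/2$ or $\max_{l\le k}|X_l|\ge k^2$. We have
$U_k\le U_k^-$ and $N\psi^k\le e^{CL^2}$. By \eqref{e:cell} and
Lemma~\ref{lem:walk}(ii), the expected number of atypical chains is at most
$e^{CL^2-ck}\le N^{-1}$.

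If the chain is not atypical, then
\[
 U_k=U_k^--4bL^{-2}T_k\le bL^2-2bL^2<-W.
\]
Let $j$ be the first index with $U_j<\max_{l\le j}U_l-W$, and let $i<j$ be an
index at which this maximum is attained. Then
\begin{equation}\label{e:cross}
 U_l-U_i\in[-W,0]\quad\text{for }i\le l<j,\qquad U_j-U_i<-W.
\end{equation}
The sites $x_i,\dots,x_j$ form a chain. Since $|X_i|<k^2$, it starts in one of
at most $Ck^{2d}$ cells. By \eqref{e:cell} and Lemma~\ref{lem:strip}(i), the
expected number of chains that start in these cells and satisfy
\eqref{e:cross} is at most
\[
 Ck^{2d}Ne^{-W}\sum_{g\ge1}\psi^g\,
 \hP\big[U_l\in[-W,0]\text{ for all }l\le g-1\big]
 \le Ck^{2d}L^2N^{-\delta}.
\]
As $k$ is polynomial in $\log N$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
Let $\rho=|z-z'|$ and $p(a)=\PP[E(z,z',a)]$. By \eqref{e:cell} and
Lemma~\ref{lem:walk}(ii),
\begin{equation}\label{e:crude}
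 p(a)\le e^{a+C_0L^2}\,\hP\big[|X_k|\ge\rho-\sqrt d\,\big]
 \le e^{a+C_0L^2}\min(1,e^{Ck-c\rho})
\end{equation}
for a constant $C_0$.

Suppose first that $\rho\le k^2$, and split the sum over $a$ into three parts.
For $a>bL^2$ we use $p(a)\le1$. For $-2C_0L^2<a\le bL^2$ we use
Lemma~\ref{lem:rare}. For $a\le-2C_0L^2$ we use $p(a)\le e^{a/2}$, which
follows from \eqref{e:crude}. Since $\alpha L^2=\sqrt L$,
\[
 \sum_ae^{-\alpha a}p(a)^{1/2}
 \le C\alpha^{-1}e^{-b\sqrt L}+CL^2e^{2C_0\sqrt L}N^{-c}+Ce^{-cL^2}
 \le e^{-c\sqrt L}.
\]
There are at most $Ck^{2d}$ such $z'$, so their total contribution tends to $0$.

If $\rho>k^2$, then \eqref{e:crude} gives $p(a)\le\min(1,e^{a-c\rho})$, and so
\[
 \sum_ae^{-\alpha a}p(a)^{1/2}\le C\alpha^{-1}e^{-c\alpha\rho}.
\]
The sum of this bound over $|z-z'|>k^2$ tends to $0$, because
$\alpha k^2\ge L^6$.
\end{proof}

\section{Proof of Theorem~\ref{thm:second}: the lower bound}\label{sec:lower}

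A closed convex set is the intersection of its supporting half-spaces. The
inner inclusion in Theorem~\ref{thm:second} is therefore a consequence of the
next proposition.

\begin{proposition}\label{prop:lower}
Let $\beta>\pi^2$. For small $r$ and all unit vectors $u$,
\[
 h_r(u)\ge v_r\big(1-\beta/(2L^2)\big).
\]
\end{proposition}

Fix $\delta\in(0,1)$ with $\beta(1-\delta)^2>\pi^2$. Let $W=(1-\delta)L$, and
let $k=\lceil KL^2\rceil$ be given by Lemma~\ref{lem:strip}(ii). Set
\[
 D=\sqrt L,\qquad Y=N^{\delta/4},\qquad
 H=N^{1-\delta/2}/r=N^{-\delta/2}n^{d/2}.
\]
Note that $k$ and $e^{CD}$ are $N^{o(1)}$, and that $\psi^k\le C$.

We reveal the model step by step. A site is \emph{inspected} once the value of
$\eta$ there has been revealed. Certain occupied inspected sites are
\emph{recruits}, and a recruit $x$ carries a time label $\ell(x)$. Its
\emph{state} is $(T,X)=(\ell(x)/n,x\sqrt{d/n})$, and its \emph{weight} is
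$e^{-U}$, with $U$ as in \eqref{e:U}.

To \emph{use} a recruit $x$, we reveal $S^x$ up to time $Dn$. We then inspect
all sites $y$ which are not yet inspected and satisfy
\[
 \tau(x,y)\le Dn,\qquad|y-x|\le D\sqrt{n/d}.
\]
Each occupied one receives the label $\ell(y)=\ell(x)+\tau(x,y)$. If its state
has $U\in[0,W]$, it becomes a recruit and is called a \emph{child} of $x$.
Otherwise it is discarded.

Every recruit is used at most once, and every site is inspected at most once.
Given everything revealed so far, the walks of the unused recruits are thus
independent simple random walks, and $\eta$ is i.i.d.\ Bernoulli on the
uninspected sites, independently of these walks.

Choose a unit vector $u'\perp u$. For integers $j\ge0$ and $i$ with $i+j$ even,
define the set of states
\[
 \cB_{i,j}=\big\{W/3\le U\le2W/3,\ |T-jk|\le L,\ |X^\perp-3iLu'|\le L\big\}.
\]
For small $r$ these sets are pairwise disjoint. We say that $(i,j)$ is
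\emph{seeded} if there are unused recruits in $\cB_{i,j}$ of total weight at
least $Y$. Weights are at most $1$, so we can then select \emph{seeds} among
them with total weight in $[Y,Y+1]$.

For the initial seeds we take a deterministic set of sites with label $0$ and
state in $\cB_{0,0}$. This is possible because there are at least
$cn^{d/2}\ge cN$ such sites, each of weight at least $N^{-2/3}$. Let $\Omega_0$
be the event that these seeds are occupied and that $S^0$ visits all of them by
a time $t_0$. For large $t_0$ it has positive $\PP_0$-probability. We condition
on $\Omega_0$ and declare the seeds and the origin inspected. These are at most
$1+(Y+1)e^W\le H$ sites. The origin is not a recruit. By induction, every
recruit $x$ belongs to $\cV_{t_0+\ell(x)}$.

We treat the pairs $(i,j)$ level by level in $j$, and from left to right within
a level. If $(i,j)$ is seeded, we run its \emph{block}. We use its seeds, which
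form generation $0$, then their children, and so on, until generation $k$ has
been produced. If some use would raise the number of sites inspected in this
block above $H$, we \emph{abort} the block just before that inspection. The
block is \emph{successful} if it is not aborted and if, for both signs, its
recruits of generation $k$ in $\cB_{i\pm1,j+1}$ have total weight at least $Y$.
A successful block seeds both $(i-1,j+1)$ and $(i+1,j+1)$.

\begin{lemma}\label{lem:block}
Given everything revealed before a block is run, the block is successful with
probability $1-o(1)$, uniformly in $(i,j)$ and in the past.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $p<1$ be so large that independent oriented site percolation with parameter
$p$ on the pairs $(i,j)$ survives with positive probability (see
\cite{Dur84}). Take $r$ so small that the probability in Lemma~\ref{lem:block}
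is at least $p$. Call a seeded pair open if its block is successful. Call any
other pair open with probability $p$, independently.

Each pair is open with conditional probability at least $p$, given the past. So
the open pairs stochastically dominate independent percolation with parameter
$p$. Along an open oriented path from $(0,0)$ all pairs are seeded. Hence, with
positive probability, every level $j$ contains a seeded pair.

Let $x_j$ be a seed at level $j$. Then $\ell(x_j)\ge(jk-L)n\to\infty$ and
$x_j\in\cV_{t_0+\ell(x_j)}$. Since its state has $U\le W$, formula
\eqref{e:lag} gives
\[
 u\cdot x_j\ge v_r\big(1-\beta/(2L^2)\big)\ell(x_j)-W\sqrt{n/(2d)}.
\]
The limit in \eqref{e:support} is deterministic, so the proposition follows.
\end{proof}

To prove Lemma~\ref{lem:block} we compare a block with the branching random
walk in which every frog sees a fresh environment. The two differ only through
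sites that have already been inspected. These are controlled by the next lemma,
whose proof is given in Section~\ref{sec:overlap}.

\begin{lemma}\label{lem:overlap}
For $x\in\ZZ^d$ let $R=\{S^x_j:0\le j\le Dn\}$.
\begin{enumerate}[(i)]
\item $r\,\EE[|R|]\le N^{o(1)}$ and $r^2\,\EE[|R|^2]\le N^{o(1)}$.
\item For every deterministic set $F\subset\ZZ^d$ with
$|F|\le N^{-\delta/4}n^{d/2}$, we have $r\,\EE[|R\cap F|]\le N^{-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
All probabilities are conditional on the past of the block $(i,j)$. For the
analysis we let the block run to its end without aborting. The number of uses
is then still bounded by a deterministic constant. Let $\iota$ be the index of
the use at which the block would be aborted, with $\iota=\infty$ if there is
none. Let $w_l\in[e^{-W},1]$ be the weight of the $l$-th recruit used, and let
$\mathcal F_{l-1}$ be the information available before this use. Then
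$\{l\le\iota\}\in\mathcal F_{l-1}$.

We first show that abortion is unlikely. Given $\mathcal F_{l-1}$, the expected
total weight of the children of the $l$-th recruit is at most $\psi w_l$.
Therefore
\begin{equation}\label{e:weight}
 \EE\Big[\sum_lw_l\Big]\le k\psi^k(Y+1)\le N^{o(1)}Y.
\end{equation}
The number of uses is at most $e^W\sum_lw_l$. By Lemma~\ref{lem:overlap}(i),
each use inspects at most $N^{o(1)}/r$ sites in conditional mean. The Markov
inequality gives
\begin{equation}\label{e:abort}
 \PP[\iota<\infty]\le\frac{N^{o(1)}e^WY}{rH}=N^{-\delta/4+o(1)}.
\end{equation}

Next we bound the set of previously inspected sites that a recruit can meet. By
\eqref{e:U}, the states in $\cB_{i,j}$ have their $X$-coordinate within
distance $CL$ of the point
\[
 \sqrt2\big(1-\beta/(2L^2)\big)jk\,u+3iLu'.
\]
In the same units, all sites inspected by the block lie within distance $CL+kD$
of this point. The points belonging to different pairs are at least $L$ apart.
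So at most $N^{o(1)}$ earlier blocks have inspected sites in the region
accessible to the present one, and each of them inspected at most $H$ sites.
Let $F_l$ be the set of sites in this region that were inspected before the
$l$-th use. Including the initial sites, we obtain on $\{l\le\iota\}$
\begin{equation}\label{e:F}
 |F_l|\le N^{o(1)}H\le N^{-\delta/4}n^{d/2}.
\end{equation}

We now turn to the refreshed process. Fix one of the two target sets
$\cB=\cB_{i\pm1,j+1}$. Let $m_D$ be the restriction of $m$ to
$\{T\le D,|X|\le D\}$. For a state $z$, define recursively
\begin{align*}
 f_k(z)&=e^{-U(z)}\mathbf 1_{\cB}(z),\\
 f_g(z)&=\int f_{g+1}(z+\zeta)\,\mathbf 1_{\{U(z+\zeta)\in[0,W]\}}\,m_D(d\zeta),
 \qquad0\le g<k.
\end{align*}
This is the expected weight that a recruit of generation $g$ would deliver to
$\cB$ if every frog had its own environment. Clearly
$f_g(z)\le\psi^{k-g}e^{-U(z)}\le Ce^{-U(z)}$.

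For $z\in\cB_{i,j}$, the quantity $e^{U(z)}f_0(z)$ is an expression of the form
treated in Lemma~\ref{lem:strip}(ii), with the extra requirement that all $k$
links satisfy $T\le D$ and $|X|\le D$. By Lemma~\ref{lem:walk}(ii), this
requirement costs at most $C\psi^kke^{-cD}=o(1)$. Hence
\begin{equation}\label{e:f0}
 f_0(z)\ge3e^{-U(z)}\qquad\text{for all }z\in\cB_{i,j}.
\end{equation}

Give a recruit of generation $g$ in state $z$ the \emph{value} $f_g(z)$. Let
$\Phi_l$ be the total value of those recruits of the block which are still
unused after $l$ uses. By \eqref{e:f0}, $\Phi_0\ge3Y$. The final value of
$\Phi$ is the total weight of generation $k$ in $\cB$.

The increment $\Phi_l-\Phi_{l-1}$ is the total value of the children of the
$l$-th recruit minus its own value. Along a link with $|X|\le D$, the weight
grows by a factor of at most $e^{\sqrt2D}$. So every possible child has value
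at most $N^{o(1)}w_l$. By the recursion for $f_g$, the increment would have
conditional mean zero if no site had been inspected before. The only loss comes
from the sites of $R\cap F_l$, where $R$ is the range of the walk being
revealed. Thus \eqref{e:F} and Lemma~\ref{lem:overlap}(ii) give, on
$\{l\le\iota\}$,
\begin{equation}\label{e:drift}
 0\ge\EE[\Phi_l-\Phi_{l-1}\mid\mathcal F_{l-1}]\ge-N^{-c+o(1)}w_l.
\end{equation}
Given the walk, the number of children is dominated by a binomial variable with
parameters $|R|$ and $r$. By Lemma~\ref{lem:overlap}(i) its second moment is at
most $N^{o(1)}$, and therefore
\begin{equation}\label{e:var}
 \operatorname{Var}(\Phi_l-\Phi_{l-1}\mid\mathcal F_{l-1})
 \le N^{o(1)}w_l^2\le N^{o(1)}w_l.
\end{equation}

Write $\Phi_{l\wedge\iota}-\Phi_0$ as the sum of a predictable process and a
martingale. By \eqref{e:weight} and \eqref{e:drift}, the final value of the
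predictable part has absolute mean at most $N^{-c+o(1)}Y$. By \eqref{e:weight}
and \eqref{e:var}, the final value of the martingale has variance at most
$N^{o(1)}Y=o(Y^2)$. With probability $1-o(1)$ both are at least $-Y$, and then
the stopped process ends at a value of at least $Y$. Together with
\eqref{e:abort} and a union bound over the two targets, this proves the lemma.
\end{proof}

\section{Ignoring inspected sites}\label{sec:overlap}

Here we prove Lemma~\ref{lem:overlap}. By translation invariance we may take
$x=0$. For $\lambda\ge0$ let
\[
 G_\lambda(y)=\sum_{j\ge0}e^{-\lambda j}\,\PP[S^0_j=y].
\]
For $\lambda>0$ the strong Markov property gives
\begin{equation}\label{e:hit}
 \EE[e^{-\lambda\tau(0,y)}]=G_\lambda(y)/G_\lambda(0).
\end{equation}
Estimate \eqref{e:green} in the appendix shows that $G_{1/n}(0)\ge crn$. Hence,
for every set $F\subset\ZZ^d$,
\begin{equation}\label{e:RF}
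 r\,\EE[|R\cap F|]\le re^D\sum_{y\in F}\frac{G_{1/n}(y)}{G_{1/n}(0)}
 \le\frac{Ce^D}n\sum_{j\ge0}e^{-j/n}\,\PP[S^0_j\in F].
\end{equation}

Taking $F=\ZZ^d$ gives $r\,\EE[|R|]\le Ce^D=N^{o(1)}$. For the second moment,
order the two sites of a pair by their hitting times and apply the strong
Markov property at the earlier one. This gives
$\EE[|R|^2]\le2\,\EE[|R|]^2$, and (i) follows.

For (ii), put $\kappa=N^{-\delta/4}$, so that $|F|\le\kappa n^{d/2}$. Recall
that $\sup_y\PP[S^0_j=y]\le Cj^{-d/2}$. For $j>\kappa^{1/d}n$ we therefore have
\[
 \PP[S^0_j\in F]\le C\kappa n^{d/2}(\kappa^{1/d}n)^{-d/2}=C\kappa^{1/2}.
\]
For the remaining $j$ we bound the probability by $1$. Then \eqref{e:RF} yields
\[
 r\,\EE[|R\cap F|]\le Ce^D\big(n^{-1}+\kappa^{1/d}+\kappa^{1/2}\big)\le N^{-c},
\]
because $e^D=N^{o(1)}$ and $n^{-1}\le N^{-c}$. \qed

\appendix
\section{The Laplace transform of the link measure}\label{app}

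We prove Lemma~\ref{lem:laplace}. We first show that, uniformly for $s$ in
compact subsets of $(0,\infty)$,
\begin{equation}\label{e:green}
 G_{s/n}(0)=rn\,\big(1+O(N^{-c})\big).
\end{equation}
This is a quantitative form of the slow variation of the escape probability.
The bounds on return probabilities that we use can be found in \cite{LL10}.

For $d\ge3$ we have $G_0(0)=1/\gamma_d=rn$ and
\[
 0\le G_0(0)-G_{s/n}(0)\le C\sum_{j\ge1}\min(1,j/n)\,j^{-3/2}\le Cn^{-1/2}.
\]
Since $N=\gamma_d^{-1}n^{d/2-1}$, this proves \eqref{e:green}.

For $d=2$ we have $\PP[S^0_{2j}=0]=(\pi j)^{-1}+O(j^{-2})$, and odd times do
not contribute. Hence
\[
 G_{s/n}(0)=-\frac1\pi\log(1-e^{-2s/n})+O(1)=\frac1\pi\log n+O(1).
\]
In this case $N=rn=\pi^{-1}\log(1/r)$ and $\log n=\log(1/r)+\log N$. So
$G_{s/n}(0)=N+O(\log N)$, and \eqref{e:green} holds again.

Now let $\lambda=s/n$ and $\theta=\xi\sqrt{d/n}$. The moment generating
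function of one step is
\[
 \varphi(\theta)=\frac1d\sum_{i=1}^d\cosh\theta_i
 =1+\frac{|\xi|^2}{2n}+O(n^{-2}).
\]
On the compact sets considered in the lemma, it follows that
\[
 n\big(1-e^{-\lambda}\varphi(\theta)\big)=s-|\xi|^2/2+O(n^{-1}),
\]
and this is bounded away from $0$. In particular
$\sum_ye^{\theta\cdot y}G_\lambda(y)=(1-e^{-\lambda}\varphi(\theta))^{-1}$.
Using \eqref{e:hit}, we arrive at the identity
\[
 M(s,\xi)=r\sum_{y\ne0}e^{\theta\cdot y}\,\frac{G_\lambda(y)}{G_\lambda(0)}
 =\frac{rn}{G_{s/n}(0)}\cdot\frac1{n(1-e^{-\lambda}\varphi(\theta))}-r.
\]
Both $r$ and $n^{-1}$ are $O(N^{-c})$, so the lemma follows from
\eqref{e:green}. \qed

\begin{thebibliography}{AMPR01}

\bibitem[AMP02]{AMP02}
O.~S.~M. Alves, F.~P. Machado and S.~Yu. Popov, \emph{The shape theorem for the
frog model}, Ann. Appl. Probab. \textbf{12} (2002), 533--546.

\bibitem[AMPR01]{AMPR01}
O.~S.~M. Alves, F.~P. Machado, S.~Yu. Popov and K.~Ravishankar, \emph{The shape
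theorem for the frog model with random initial configuration}, Markov Process.
Related Fields \textbf{7} (2001), 525--539.

\bibitem[BBS13]{BBS13}
J.~Berestycki, N.~Berestycki and J.~Schweinsberg, \emph{The genealogy of
branching Brownian motion with absorption}, Ann. Probab. \textbf{41} (2013),
527--618.

\bibitem[BD97]{BD97}
\'E.~Brunet and B.~Derrida, \emph{Shift in the velocity of a front due to a
cutoff}, Phys. Rev. E \textbf{56} (1997), 2597--2604.

\bibitem[BG10]{BG10}
J.~B\'erard and J.-B. Gou\'er\'e, \emph{Brunet--Derrida behavior of
branching-selection particle systems on the line}, Comm. Math. Phys.
\textbf{298} (2010), 323--342.

\bibitem[BZ18]{BZ18}
N.~Berestycki and L.~Z. Zhao, \emph{The shape of multidimensional
Brunet--Derrida particle systems}, Ann. Appl. Probab. \textbf{28} (2018),
651--687.

\bibitem[CKN]{CKN}
V.~H. Can, N.~Kubota and S.~Nakajima, preprint on the rate of divergence of the
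time constant of the frog model with vanishing initial density (cited from
memory).

\bibitem[\v CW15]{CW15}
J.~\v Cern\'y and T.~Wassmer, \emph{Randomly trapped random walks on $\ZZ^d$},
Stochastic Process. Appl. \textbf{125} (2015), 1032--1057.

\bibitem[Dur84]{Dur84}
R.~Durrett, \emph{Oriented percolation in two dimensions}, Ann. Probab.
\textbf{12} (1984), 999--1040.

\bibitem[GHS11]{GHS11}
N.~Gantert, Y.~Hu and Z.~Shi, \emph{Asymptotics for the survival probability in
a killed branching random walk}, Ann. Inst. Henri Poincar\'e Probab. Stat.
\textbf{47} (2011), 111--129.

\bibitem[GM90]{GM90}
G.~R. Grimmett and J.~M. Marstrand, \emph{The supercritical phase of
percolation is well behaved}, Proc. Roy. Soc. London Ser. A \textbf{430}
(1990), 439--457.

\bibitem[Kub20]{Kub20}
N.~Kubota, \emph{Continuity for the asymptotic shape in the frog model with
random initial configurations}, Stochastic Process. Appl. \textbf{130} (2020),
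5709--5734.

\bibitem[LL10]{LL10}
G.~F. Lawler and V.~Limic, \emph{Random walk: a modern introduction}, Cambridge
University Press, 2010.

\bibitem[MMQ11]{MMQ11}
C.~Mueller, L.~Mytnik and J.~Quastel, \emph{Effect of noise on front
propagation in reaction-diffusion equations of KPP type}, Invent. Math.
\textbf{184} (2011), 405--453.

\bibitem[Mog74]{Mog74}
A.~A. Mogul'skii, \emph{Small deviations in a space of trajectories}, Theory
Probab. Appl. \textbf{19} (1974), 726--736.

\bibitem[Pem09]{Pem09}
R.~Pemantle, \emph{Search cost for a nearly optimal path in a binary tree},
Ann. Appl. Probab. \textbf{19} (2009), 1273--1291.

\bibitem[Rei00]{Rei00}
D.~Reimer, \emph{Proof of the van den Berg--Kesten conjecture}, Combin. Probab.
Comput. \textbf{9} (2000), 27--32.

\bibitem[RS04]{RS04}
A.~F. Ram\'irez and V.~Sidoravicius, \emph{Asymptotic behavior of a stochastic
combustion growth process}, J. Eur. Math. Soc. \textbf{6} (2004), 293--334.

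\bibitem[TW99]{TW99}
A.~Telcs and N.~C. Wormald, \emph{Branching and tree indexed random walks on
fractals}, J. Appl. Probab. \textbf{36} (1999), 999--1011.

\end{thebibliography}

\end{document}
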